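\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[equation]{Question}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\re}{Re}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
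\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title{Perfectoid universal covers via non-abelian Hodge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a $p$-adic version of the linear Shafarevich conjecture.
In particular, for almost all $p$, a smooth projective variety with linear fundamental group
has a perfectoid universal \'etale cover over $\CC_p$ exactly when its complex universal cover is Stein.
In the reductive case this holds for every $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The period sheaves of $p$-adic Hodge theory are computed on perfectoid covers.
This is so in Scholze's definition~\cite{Sch13}, and also in the description of Guo--Li~\cite{GL21},
who identify their values with derived de Rham complexes of perfectoid algebras.
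Such covers are usually made by extracting roots of coordinates, so they are local and not canonical.

Some varieties have a single global perfectoid cover.
Scholze found one for Shimura varieties of Hodge type~\cite{Sch15}.
Later, the limit $\wt X$ of all pointed connected finite \'etale covers of $X$ was shown to be perfectoid
for abelian varieties and for curves of positive genus~\cite{BGH22}.
These proofs rest on $p$-divisible groups, which a general variety does not provide.

There is one evident obstruction. If a curve in $X$ has finite image in $\pi_1(X)$, then a cover of it maps to $\wt X$,
whereas a perfectoid space contains no rigid curve.
The same curves prevent the complex universal cover from being Stein.
Shafarevich asked whether contracting them always produces a Stein space.
The answer is yes for reductive fundamental groups by Eyssidieux~\cite{Eys04},
and for linear ones by Eyssidieux--Katzarkov--Pantev--Ramachandran~\cite{EKPR12}.
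A counterexample without linearity has been announced in~\cite{OAI26}.

In this article we prove the $p$-adic counterparts of these two theorems.
Let $X$ be a smooth connected projective variety over $\CC$, regarded over $\CC_p$ through an isomorphism $\CC\cong\CC_p$.
A representation of $\pi_1(X)$ is \emph{large} if it has infinite image on $\pi_1(W)$ for every
nonconstant map $W\to X$ from a smooth connected projective variety.

\begin{theorem}[{see Theorem~\ref{main}}]\label{intro large}
Suppose that $\pi_1(X)$ has a large representation $\rho\colon\pi_1(X)\to\GL_n(\CC)$.
Then for all but finitely many $p$, and for every $p$ if $\rho$ is semisimple, $\wt X$ is a perfectoid space.
More precisely, $X$ has a $p$-adic Lie cover in which the preimage of every affinoid open is affinoid perfectoid.
\end{theorem}

Without largeness we obtain the analogue of holomorphic convexity.

\begin{theorem}[{see Corollary~\ref{convex}}]\label{intro convex}
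Suppose that $\pi_1(X)$ has a faithful complex linear representation $\rho$.
Then the following hold for all but finitely many $p$, and for every $p$ if $\rho$ is semisimple.
\begin{enumerate}
\item $\wt X$ has a proper surjection with connected fibres onto a perfectoid space.
\item $\wt X$ is perfectoid if and only if the universal cover of $X(\CC)$ is Stein.
\end{enumerate}
\end{theorem}

The proof has a local half and a global half. They meet in the geometric Sen map
\[
\theta_L\colon T_X\otimes\wh\cO_X\longrightarrow \End(L)\otimes\wh\cO_X
\]
of a $\ZZ_p$-local system $L$, constructed by Pan~\cite{Pan22} and Rodr\'iguez Camargo~\cite{RC}.

\begin{theorem}[{see Theorem~\ref{criterion}}]\label{intro local}
If a rigid space has a stratification by smooth subspaces on each of which the Sen map of $L$ is fibrewise injective,
then the tower trivializing $L$ is affinoid perfectoid over every affinoid open.
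\end{theorem}

With one stratum, this is the sufficiency direction of~\cite[Conjecture 3.3.5]{RC}, read for diamonds.
He proved a pointwise form of it~\cite{He}, and Bellovin--Cai--Howe proved it for covers of abelian varieties~\cite{BCH}.
The opposite direction is false, by Qiu--Yu~\cite{QY}.
Our argument uses the device behind Colmez's theorem that $\overline\QQ_p$ is dense in $B_{\mathrm{dR}}^+$~\cite{Col12}:
on a suitable finite \'etale cover, any $1$-form is close to the differential of a small function.
This turns long stretches of the tower into Kummer towers.

The global half has to produce $L$, and $\rho$ itself need not work.
For instance, the \'etale quotient of the Tate module of an ordinary elliptic curve is large and has zero Sen map.
Nor do we know how the $p$-adic and the complex Higgs bundle of a given representation are related.
We therefore use all local systems at once.

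\begin{theorem}[{see Theorem~\ref{kernel}}]\label{intro global}
Let $W\to X$ be a map from a smooth projective variety, and let $v$ be a rational vector field on $W$ with a Zariski dense integral curve.
If $v$ is killed by the Sen maps of all $\ZZ_p$-local systems on $X$,
then every semisimple complex local system on $X$ has finite monodromy on $W$.
\end{theorem}

Heuer's $p$-adic Simpson correspondence~\cite{Heu25} turns the hypothesis into one about algebraic Higgs bundles.
A functional transcendence argument, modelled on~\cite{BCFN}, shows that their restrictions to $W$ cannot move.
This leaves finite sets, which we compare by counting with companions,
as Esnault--Groechenig~\cite{EG18} and de Jong--Esnault~\cite{dJE} do for integrality.

Our method leaves out finitely many primes when $\rho$ is not semisimple.

\begin{question}
Do Theorems~\ref{intro large} and~\ref{intro convex} hold for every $p$ without semisimplicity?
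\end{question}

Section~\ref{notation} fixes notation and states the results we use.
Section~\ref{local} proves Theorem~\ref{intro local}.
Section~\ref{global} proves Theorem~\ref{intro global} and deduces the main theorems.

\section{Notation and Conventions}\label{notation}

\subsection{Notation}
Put $C=\CC_p$ and trivialize Tate twists. Rigid spaces are over $C$.
Limits of rigid spaces are taken in diamonds, and \emph{perfectoid} means representable by a perfectoid space.
Norms are supremum norms. The norm of a matrix, or of a form in a given basis, is that of its largest entry.
We write $\BB^d$ and $\TT^d$ for the unit polydisc and the unit torus.
A \emph{toric chart} is a composite of rational embeddings and finite \'etale maps with target $\TT^d$.

We abbreviate
\[
H^i(Y)=H^i(Y_{\text{\'et}},\cO^+/p).
\]
This turns limits of affinoids into colimits and almost agrees with v-cohomology.
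We call $Y$ \emph{acyclic} if $H^i(Y)$ is almost zero for $i>0$.
Affinoid perfectoids are acyclic, and every affinoid has an affinoid perfectoid pro-finite-\'etale cover~\cite[Section 4]{Sch13}.

For a $\ZZ_p$-local system $L$ of rank $r$ on $Y$, let $Y_n$ be the space of bases of $L/p^n$, and put $Y_L=\lim Y_n$.
For $N\le n$, the cover $Y_{n+N}\to Y_n$ is a torsor under $M_r(\ZZ/p^N)$.

\subsection{The Sen map}\label{sen}
A pro-\'etale vector bundle on a smooth rigid space $Y$ has a canonical Higgs field, compatible with pullback~\cite[Theorem 3.3.2]{RC}.
For $L\otimes\wh\cO$ this is the Sen map $\theta_L$.
We call $L$ \emph{immersive} if $\theta_L$ is injective on every fibre.

We use the following local description, see~\cite[Section 3.2]{RC} or~\cite[Section 2.2]{QY}.
\'Etale locally there are a toric chart $(t_1,\dots,t_d)$, commuting matrices $\theta_i$ over $\cO_Y$,
and a basis of $L\otimes\wh\cO$ over the toric tower.
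In this basis $\gamma\in\ZZ_p^d$ acts by $\exp(\sum\gamma_i\theta_i)$, and $\theta_L=\sum\theta_i\dlog t_i$.

\subsection{The complex Simpson correspondence}
Let $Y$ be smooth, connected and projective over $\CC$.
Let $\cH(Y)$ be the category of semistable Higgs bundles with vanishing rational Chern classes.
The following facts are in~\cite[Sections 1, 3, 4]{Sim92} and~\cite[Sections 6, 7, 10]{Sim94}.

\begin{enumerate}
\item[(S1)] There is an exact tensor equivalence between $\cH(Y)$ and complex local systems, compatible with fibres and pullback.
Stable objects correspond to irreducible ones, and pullback preserves semisimplicity.
Polystable objects fixed by scaling the Higgs field come from polarized complex variations of Hodge structure.
\item[(S2)] Each object has the form $(H,D''+\eta)$, where $(H,D',D'')$ is a harmonic bundle and $\eta$ is a strictly triangular
$\End(H)$-valued $1$-form with $D'\eta=0$. Its flat connection is $D'+D''+\eta$.
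All morphisms commute with $D'$, so $D'$ is intrinsic.
\item[(S3)] Framed objects of rank $n$ have a fine moduli scheme.
The coarse spaces $M_{\mathrm{Dol}}(Y,n)$ and $M_{\mathrm B}(Y,n)$ are homeomorphic, with isomorphic completions at corresponding points.
Hence their irreducible components correspond. The Hitchin map is proper.
\item[(S4)] Each object has a filtration by subbundles with $\theta F^i\subset F^{i-1}\otimes\Omega^1_Y$
whose graded object is in $\cH(Y)$. Here see also~\cite[Section 5]{Lan14}.
\end{enumerate}

\subsection{The $p$-adic Simpson correspondence}
Fix a ring section $C\to B_{\mathrm{dR}}^+/\xi^2$, not necessarily continuous. It lifts all varieties and their morphisms.
Fix also an exponential for $C$. Let $Y$ be smooth, connected and projective over $C$.

\begin{enumerate}
\item[(P1)] There is an exact tensor equivalence between pro-\'etale vector bundles and Higgs bundles on $Y$, compatible with pullback.
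A bundle with its canonical Higgs field is pro-\'etale locally isomorphic to the pullback of its Higgs bundle,
and $(E,0)$ corresponds to the pullback of $E$~\cite[Theorem 1.1 and Section 1.4]{Heu25}.
\item[(P2)] Continuous $C$-representations of $\pi_1^{\text{\'et}}(Y)$ form a full subcategory of pro-\'etale vector bundles.
It consists of the bundles that are trivial on $\wt Y$, and it is closed under extensions because $H^1(\wt Y,\wh\cO)=0$~\cite[Sections 4, 5]{Heu22}.
\item[(P3)] Every Higgs line bundle with vanishing rational Chern class comes from a character~\cite[Theorem 1.1]{Heu24}.
\end{enumerate}

We write $E(L)$ for the Higgs bundle of a representation $L$.
It is algebraic, so we may view it over $\CC$.

\section{Local theory}\label{local}

\subsection{Killing cohomology}
We begin with a uniform version of the usual computation in a toric tower.
Given units $g=(g_1,\dots,g_e)$ on $V$, write $V[k]=V(g^{1/p^k})$.

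\begin{lemma}\label{uniform}
Given $e$, $0<|\lambda|<1$ and $\epsilon>0$, there is an integer $k$ with the following property.
Let $g\colon V\to\TT^e$ be a toric chart such that, for each $z\in V(C)$,
the polydisc of radius $|\lambda|$ around $g(z)$ lifts to $V$ through $z$.
Then $H^i(V)\to H^i(V[k])$ is killed by $p^\epsilon$ for all $i>0$.
\end{lemma}

\begin{proof}
Put $\delta=\epsilon/3$ and $D=\{|t_i-1|\le|\lambda|\}\subset\TT^e$.
By~\cite[Lemma 4.5]{Sch13} there is a $j$ such that
\[
|p^\delta|\max_\alpha\|b_\alpha\|\le\Big\|\sum_\alpha b_\alpha t^\alpha\Big\|,
\qquad b_\alpha\in\cO(D[j]),\quad \alpha\in\big(\ZZ[1/p]\cap[0,p^{-j})\big)^e .
\]
Every $C$-point of $V$ lies on a translate of $D$, so the same inequality holds on $V$ with the same $j$.
Let $B$ be the perfectoid algebra of $\lim V[k]$.
Multiplication by $p^\delta$ on $B^+/p$ thus factors through
$\bigoplus_\alpha(\cO^+(V[j])/p)g^\alpha$, equivariantly for $\Gamma=\ZZ_p^e$.

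We have $H^i(V[k])=H^i(p^k\Gamma,B^+/p)$ almost, and $p^j\Gamma$ acts on each summand by a character.
Choose $l$ such that $\zeta_{p^{l+1}}-1$ divides $p^\delta$.
If the character has order greater than $p^l$, the cohomology of the summand is killed by $p^\delta$.
Otherwise $p^{j+l}\Gamma$ acts trivially, and restriction to $p^{j+l+1}\Gamma$ is zero in positive degrees.
So $k=j+l+1$ works.
\end{proof}

Such statements descend along Galois covers, with a loss that is independent of the group.

\begin{lemma}\label{descent}
Let $Y^0\leftarrow Y^1\leftarrow\dots\leftarrow Y^{2d}$ be finite \'etale maps of affinoids of dimension $d$.
Let $V^0\to Y^0$ be a torsor under a finite group $Q$, with pullbacks $V^j$.
If each $H^i(V^j)\to H^i(V^{j+1})$ is killed by $p^\epsilon$ for all $i>0$,
then $H^i(Y^0)\to H^i(Y^{2d})$ is killed by $p^{2d\epsilon}$ for all $i>0$.
\end{lemma}

\begin{proof}
The pushforward of $\cO^+/p$ from $V^j$ has induced $Q$-modules as geometric stalks.
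So its derived coinvariants are $\cO^+/p$, via the trace.
The \'etale cohomological dimension of $Y^j$ is at most $2d$~\cite[Section 2.8]{Hub96}.
We get convergent spectral sequences
\[
H_a(Q,H^b(V^j))\Longrightarrow H^{b-a}(Y^j),
\]
functorial in $j$. In positive total degree only $1\le b\le2d$ contribute.
Hence $H^i(Y^j)$ has a filtration with at most $2d$ steps, and $p^\epsilon$ times each transition map vanishes on its graded pieces.
\end{proof}

\subsection{Local systems on small discs}
Until Proposition~\ref{smooth}, let $U$ be an affinoid with an \'etale map $T\colon U\to\BB^d$, where $d\ge1$.
Let $L$ be a $\ZZ_p$-local system of rank $r$ on $U$, and put $e=r^2$.
In the tautological basis on $U_L$, the Sen map is an $e$-tuple $\omega$ of $1$-forms with coefficients in $\wh\cO(U_L)$.

A \emph{disc of level $m$} in an affinoid $Y$ \'etale over $U$ is a map $\BB^d\to Y$ on which $T=T(0)+p^mu$,
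where $u$ is the coordinate of $\BB^d$.
The derivations $\partial/\partial T_i$ are bounded on $\cO(Y)$.
So for large $m$, Taylor's formula makes each $C$-point of $Y$ the centre of a unique such disc.
A finite \'etale cover of $U$ is \emph{$m$-split} if it is trivial on all discs of level $m$ in $U$.
Each cover is $m$-split for large $m$, and the property passes to fibre products and components.

Integrating $\dlog h$ term by term shows that, for a unit $h$ on $\BB^d$,
\begin{equation}\label{root}
\|\dlog h\|\le|p|^{s+1}\quad\Longrightarrow\quad h\text{ is a $p^s$-th power on }p\BB^d .
\end{equation}

\begin{lemma}\label{disc}
There is a constant $K$ such that the following hold for all large $c$ and $n$.
\begin{enumerate}
\item $U_n$ is $(n+c)$-split.
\item Let $D\to U_n$ be a disc of level $n+c$, and lift its universal pro-finite-\'etale cover $\wt D$ to $U_L$.
Then $U_{2n}\times_{U_n}D$ is the Kummer torsor of an $e$-tuple of units $h$ on $D$ with
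$\|\dlog h-p^{-n}\omega\|\le K|p|^n$ in the basis $du$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta$ be the Galois group of $\wt D\to D=\BB^d$, and put $R=\wh\cO(\wt D)$.
Then $R^\Delta=\cO(D)$, and $H^1(\Delta,R)=\Omega^1(D)$, with the Kummer class of a unit going to its logarithmic derivative.
Moreover $H^1(\Delta,R^+)$ has bounded torsion and bounded image in $\Omega^1(D)$.
See~\cite[Lemmas 4.5, 5.5, 5.6]{Sch13} and~\cite[Proposition 3.23, Lemma 3.24]{Sch13b}.

Let $D\to U_n$ be a disc of level $m\ge n$, with $n$ large.
Below, the constants in $O(\cdot)$ do not depend on $D$, $m$ or $n$.
Cover $U$ by finitely many charts as in Section~\ref{sen}. The disc lifts to one of them.
Let $A\in\GL_r(R)$ express the basis given there in the tautological one. Then $A^{\pm1}=O(1)$, and
\[
\mu(\sigma)\,\sigma(A)=A\exp\Big(\sum\gamma_i(\sigma)\theta_i\Big),\qquad
\omega=\sum A\theta_iA^{-1}\dlog t_i .
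\]
Here $\mu\colon\Delta\to1+p^nM_r(\ZZ_p)$ is the monodromy, and $\gamma_i$ is the Kummer cocycle of $t_i$.
Both $\gamma_i$ and $\dlog t_i$ are $O(p^m)$.

Thus $\sigma(A)-A=O(p^n)$. Bounded torsion gives $A_0\in\GL_r(\cO(D))$ with $A=(1+Y)A_0$ and $Y=O(p^n)$.
With $\theta_i'=A_0\theta_iA_0^{-1}$, the first relation becomes
\[
\mu(\sigma)-1=\sum\gamma_i(\sigma)\theta_i'-(\sigma Y-Y)+O(p^{2n}).
\]
Since $\operatorname{Pic}(D)=0$, the homomorphism $p^{-n}(\mu-1)$ modulo $p^n$ is the Kummer cocycle of a tuple of units $h$.
So the class $\dlog h-p^{-n}\sum\theta_i'\dlog t_i$ is represented by a cocycle that is $O(p^n)$. Therefore
\[
\dlog h=p^{-n}\omega+O(p^n).
\]
This proves (2).

It also gives $\dlog h=O(p^{\min(n,m-n)})$.
Choose $c_1$ such that this forces $\|\dlog h\|\le|p|^2$ whenever $n,m-n\ge c_1$.
In that range, \eqref{root} shows that $U_{n+1}$ is $(m+1)$-split if $U_n$ is $m$-split.
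For large $c$ the cover $U_{c_1}$ is $(c_1+c)$-split, and (1) follows by induction.
\end{proof}

\subsection{Approximation by exact forms}
Assume now that $L$ is immersive.
Choose a pro-finite-\'etale surjection $Z\to U_L$ with $Z$ affinoid perfectoid and with every finite \'etale cover of $U$ split over $Z$.
The functions from finite levels of $Z$ are dense in $\wh\cO(Z)$.

The next lemma approximates $\omega$ by exact forms. As $e$ may exceed $d$, it also adds normal directions.

\begin{lemma}\label{exact}
There is a constant $b\ge1$ with the following property.
For each $M\ge0$ there are a finite level $U'$ of $Z$, an affinoid $P\subset U'\times\BB^e$ containing $U'\times\{0\}$,
and a finite \'etale map $y\colon P\to\BB^e$ such that, writing points of $P$ as $(z,w)$ and $x(z)=y(z,0)$:
\begin{enumerate}
\item $\|dx\|\le b$ and $\|dx-\omega\|\le|p|^M$ on $Z$, in the basis $dT$;
\item the partial derivatives of $T$ and $w$ with respect to $y$ have norm at most $b$;
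\item $|y(z,w)-x(z)|\le|w|$ once $|w|$ is small enough.
\end{enumerate}
\end{lemma}

\begin{proof}
View $\omega$ as an $e\times d$ matrix. It has a left inverse $\tau$ over $Z$. Put $b=\max(1,\|\omega\|,\|\tau\|)^2$.

Approximate $\omega$ by a tuple of forms $\sum a_i\,dT_i$ from a finite level. The equations
\[
S_i^{p^{2l}}+p^lS_i=T_i
\]
define a finite \'etale cover, on which $\|S_i\|\le1$ and $\|d(p^lS_i)-dT_i\|\le|p|^l$.
Put $x_0=\sum a_ip^lS_i$. For large $l$ we have $\|x_0\|<1$, and the Jacobian matrix $J$ of $x_0$ is as close to $\omega$ as we wish.
On a further finite level $U'$, the matrix $J$ has a left inverse $\tau'$ close to $\tau$.

Put $P=\{(z,w):\tau'(z)w=0,\ |w|\le\delta\}$. This is smooth of dimension $e$.
Along $w=0$, the differential of $x_0+w$ has inverse $(\tau',1-J\tau')$.
So for small $\delta$ the map $x_0+w$ is \'etale and satisfies (2).

We make it finite by a trick used in~\cite{Ach17}.
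Choose a finite map $s\colon P\to\BB^e$ by Noether normalization, and set $y=x_0+w+s^{p^q}$.
It is finite because its reduction is finite~\cite[6.3.5]{BGR}.
The new term has derivative $O(p^q)$, so for large $q$ the map $y$ is \'etale and satisfies (1) and (2).
For (3), we have $|s(z,w)-s(z,0)|\le K'|w|$ for a constant $K'$.
For small $w$ the $p^q$-th powers then differ by at most $|p|^qK'|w|$.
\end{proof}

\begin{proposition}\label{smooth}
If $L$ is immersive, then $U_L$ is acyclic.
\end{proposition}

\begin{proof}
Fix $\epsilon>0$. We choose the data in the following order.
\begin{itemize}
\item Take $b$ from Lemma~\ref{exact}, and $c$ from Lemma~\ref{disc} with $b|p|^c\le|p|^2$.
\item Take $\lambda$ with $b|\lambda|\le|p|^{c+1}$, and then $k$ from Lemma~\ref{uniform}.
\item Put $N=2dk$, and apply Lemma~\ref{exact} with $M=N+1$.
\item Let $n$ be large compared with all of this, and put $m=n+c+1$.
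\end{itemize}
It suffices to show that $H^i(U_n)\to H^i(U_{n+N})$ is killed by $p^{2d\epsilon}$ for $i>0$.

\emph{Step 1: making the tower Kummer.}
The image of $Z$ in $U'\times_UU_n$ is a finite \'etale $(n+c)$-split cover, surjective over $U_n$.
Adjoin to it units $g=(g_1,\dots,g_e)$ with
\[
g^{p^{n+2}}=\exp(p^2x).
\]
On a disc of level $n+c$ we have $|x-x(0)|\le b|p|^{n+c}$, so $\exp(p^{-n}(x-x(0)))$ converges.
Thus the new cover is still $(n+c)$-split.

On such a disc $\dlog g=p^{-n}dx$. So the units $h$ of Lemma~\ref{disc} satisfy
\[
\|\dlog(h/g)\|\le\max(K|p|^n,|p|^{M+c})\le|p|^{N+1}.
\]
By~\eqref{root}, the difference between $U_{n+N}$ and the Kummer torsor of $g$ is trivial on discs of level $m$.
Pass to this difference torsor, and take a Galois closure over each component of $U_n$.
We obtain an $m$-split cover $V$, Galois over each component of $U_n$, which maps to $U'$, carries $g$, and satisfies
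\[
V\times_{U_n}U_{n+l}=V[l]\qquad(0\le l\le N).
\]

\emph{Step 2: killing the cohomology of $V$.}
Let $P_m=\{|w|\le|p|^m\}\subset P$ and $V'=V\times_{U'}P_m$. Extend $g$ to $V'$ by
\[
g'=g\cdot\exp\big(p^{-n}(y-x)\big).
\]
This is a $p^{n+2}$-th root of the toric chart $\exp(p^2y)$ of $P_m$, and $V'$ is finite \'etale over $P_m$.
Hence $g'$ is a toric chart of $V'$.

A polydisc of radius $|\lambda|$ in the coordinate $g'$ is one of radius $|p^n\lambda|$ in the coordinate $y$.
As $n$ is large, it lifts to $P$ through any given point, and on the lift $T$ and $w$ vary by at most $b|p^n\lambda|\le|p|^m$.
So the lift stays in $P_m$ and projects into a disc of level $m$ in $U$.
Since $V$ is $m$-split, it lifts further to $V'$.
Lemma~\ref{uniform} therefore applies to $V'$.
The projection $V'\to V$ and its zero section factor the transition map as
\[
H^i(V)\to H^i(V')\to H^i(V'[k])\to H^i(V[k]).
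\]
So this map is killed by $p^\epsilon$ for $i>0$.

\emph{Step 3: descent.}
For $l\le N$ the cover $V[l]=V\times_{U_n}U_{n+l}$ is $(m+l)$-split.
So Step 2 applies to it, with $(n+l,m+l,g^{1/p^l})$ in place of $(n,m,g)$.
Now apply Lemma~\ref{descent} to $U_n\leftarrow U_{n+k}\leftarrow\dots\leftarrow U_{n+N}$.
\end{proof}

\subsection{Gluing along strata}

\begin{lemma}\label{represent}
For any affinoid $U$ and local system $L$, if $U_L$ is acyclic then it is affinoid perfectoid.
\end{lemma}

\begin{proof}
Put $B^+=\wh\cO^+(U_L)$ and $B=B^+[1/p]$.
By d\'evissage the higher v-cohomology of $\wh\cO^+$ is almost zero.
So $B^+/p^s$ is almost equal to $H^0(U_L,\cO^+/p^s)$ for $s=1/p$ and $s=1$.
Frobenius is an isomorphism $\cO^+/p^{1/p}\to\cO^+/p$ of v-sheaves, and hence $B$ is perfectoid.

The maps $\cO(U_n)\to B$ give a retraction $\Spa(B,B^+)\to U_L$ of the natural map $U_L\to\Spa(B,B^+)$.
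So $U_L$ is the limit of an affinoid perfectoid along an idempotent endomorphism, and is affinoid perfectoid.
\end{proof}

\begin{theorem}\label{criterion}
Let $Y$ be a rigid space with a $\ZZ_p$-local system $L$.
Suppose that $Y$ is a finite union of smooth Zariski locally closed subspaces on which $L$ is immersive.
Then $U_L$ is affinoid perfectoid for every affinoid open $U\subset Y$.
\end{theorem}

\begin{proof}
We may assume that $U$ is reduced, and we induct on its dimension. Dimension zero is clear.
The hypothesis passes to closed subspaces after refining the strata.
Choose a nonzerodivisor $f\in\cO^+(U)$ such that each component of $\{f\ne0\}$ is smooth with \'etale coordinates, and $L$ is immersive on it.
By induction $U_L$ is acyclic over $\{f=0\}$.
By Proposition~\ref{smooth} and Lemma~\ref{represent}, each
\[
U_L(s)=\{|f|\ge s\}\subset U_L,\qquad s\in p^{\QQ},
\]
is affinoid perfectoid.

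Let $\cF_s$ be the extension by zero of $\cO^+/p$ from $U_L(s)$.
The kernel of restriction of $\cO^+/p$ to $\{f=0\}$ is the union of the $\cF_s$.
By Lemma~\ref{represent} it suffices to show the following:
given $s$ and $\epsilon>0$, there is an $s'<s$ such that $p^\epsilon\colon\cF_s\to\cF_{s'}$ is almost zero on higher cohomology.

Choose $a\in p^{\ZZ}$ with $s^a\ge|p^\epsilon|$, and then $s''<s'<s$ with $s'^a\le|p|$.
Both sheaves vanish on $\{|f|\le s''\}$, so by Mayer--Vietoris we may compute their cohomology on $U_L(s'')$.
There the approximation lemma~\cite[Corollary 6.7]{Sch12} gives a function $h$ with $|h|=|f|^a$.
It divides $p^\epsilon$ on $U_L(s)$, and it is divisible by $p$ outside $U_L(s')$. So our map factors as
\[
\cF_s\xrightarrow{\ p^\epsilon/h\ }\cO^+/p\xrightarrow{\ h\ }\cF_{s'}.
\]
As $U_L(s'')$ is acyclic, we are done.
\end{proof}

\section{Global theory}\label{global}

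In this section $X$ is smooth, connected and projective over $C\cong\CC$, and $\Pi=\pi_1(X(\CC))$.
An $\ell$-adic local system is a continuous $\overline\QQ_\ell$-representation of the profinite completion of $\Pi$.

\subsection{Higgs bundles of $p$-adic local systems}
We first check that complex Hodge theory applies to $E(L)$. For curves, semistability goes back to Faltings~\cite{Fal05}.

\begin{lemma}\label{stable}
If $L$ is an irreducible $p$-adic local system on $X$, then $E(L)$ is a stable object of $\cH(X)$.
\end{lemma}

\begin{proof}
Choose a smooth projective alteration $Y\to X$ on which $L$ has pro-$p$ monodromy group $G$
and $E(L)$ has a full flag of Higgs subbundles, with graded pieces $(E_i,\omega_i)$.
Let $V_i$ be the corresponding graded pieces of $L\otimes\wh\cO$.
For $\ell\ne p$, the Kummer sequence defines $c_1(V_i)\in H^2(Y,\ZZ/\ell^k)$.
The class attached in this way to $(\cO,\omega)$ is additive in $\omega$, so it vanishes by divisibility.
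Thus $c_1(V_i)=c_1(E_i)$.

On the $G$-torsor over $Y$, the flag defines a map to a flag variety, so $\prod(1+c_1(V_i))=1$ there.
Pullback to this torsor is injective on cohomology modulo $\ell^k$.
Hence the rational Chern classes of $E(L)$ vanish.

For stability, restrict to a general complete intersection curve, on which $L$ stays irreducible.
Suppose that $E=E(L)$ has a Higgs quotient bundle $Q$ of degree at most $0$ and rank $0<s<\operatorname{rank}E$.
By (P3), $\det Q$ embeds in $E(\chi)$ for a character $\chi$.
The resulting map $E\to\mathcal{H}om(\wedge^{s-1}E,E(\chi))$ has kernel $\ker(E\to Q)$.
By (P2) it comes from a map of representations, so it is zero or injective. This is a contradiction.
\end{proof}

\subsection{Higgs fields killed by a vector field}
Until Theorem~\ref{kernel}, fix a map $f\colon W\to X$ with $W$ smooth, connected and projective.
Fix a rational vector field $v$ on $W$ whose germ of integral curve at some point $o$ is Zariski dense.
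This property is inherited by connected finite \'etale covers of $W$.
A Higgs bundle on $W$ is \emph{killed} if $\theta(v)=0$, and one on $X$ is killed if its pullback is.
Sums, tensor products, duals and subquotients of killed bundles are killed.

The proof of the next lemma follows the method of~\cite{BCFN}.

\begin{lemma}\label{codim}
Let $(D,\nabla)$ be a flat bundle on $W$, and let $\fg$ be the Lie algebra of its algebraic monodromy group $G$ at $o$.
Let $F^\bullet$ be a flag of holomorphic subbundles stable under $\nabla_v$, and let $\mathfrak p\subset\fg$ be the stabilizer of $F_o^\bullet$. Then
\[
\dim[\fg,\fg]\le\dim W+\dim\mathfrak p .
\]
\end{lemma}

\begin{proof}
Let $\vartheta$ be the connection form on the associated algebraic principal $G$-bundle, and let $\wt v$ be the horizontal lift of $v$.
Let $Q$ be the Zariski closure of the integral curve of $\wt v$ through the identity frame at $o$.
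By flatness the flow of $\wt v$ preserves $\vartheta$, and it also preserves $Q$.
So the rational map $q\mapsto\vartheta(T_qQ)$ from $Q$ to a Grassmannian is constant along a dense curve.
It is therefore constant, equal to some $\fk\subset\fg$, on a smooth dense open $Q^\circ$.

The Maurer--Cartan equation shows that $\fk$ is a subalgebra.
The monodromy of $\pi_1(Q^\circ)$ lies in the analytic subgroup with Lie algebra $\fk$.
As $Q^\circ$ dominates $W$, the image of $\pi_1(Q^\circ)$ in $\pi_1(W)$ has finite index.
So $\fg$ is the algebraic hull of $\fk$, and $[\fg,\fg]\subset\fk$ by Chevalley's theorem.

Finally, the position of $F^\bullet$ in a frame is constant along $\wt v$, and hence on $Q$.
So $\vartheta$ maps the vertical tangent vectors of $Q$ into $\mathfrak p$. This gives $\dim\fk\le\dim W+\dim\mathfrak p$.
\end{proof}

\begin{lemma}\label{nilpotent}
Let $(E,\theta)\in\cH(W)$ be killed, of rank $n$, and stable on every connected finite \'etale cover.
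Then $\theta-\frac1n\tr\theta$ is nilpotent.
\end{lemma}

\begin{proof}
After an \'etale cover and a twist by a killed Higgs line bundle, we may assume that $\det E$ is trivial and $\tr\theta=0$.
Take a filtration as in (S4). Form the Rees bundle $\cE=\bigoplus t^{-i}F^iE$ over $W\times\mathbb A^1$, with Higgs field $t\theta$.
Then $E_k=\cE/t^k$ is a killed object of $\cH(W)$.
It is graded, and both $t$ and the Higgs field have degree $-1$.
Let $G_k\subset\GL_n(\CC[t]/t^k)$ be its monodromy group at $o$, with Lie algebra $\fg_k$.
After another cover $G_1$ is connected, and then so is every $G_k$.

We claim that $\dim[\fg_k,\fg_k]$ is bounded.
Split the operator $D'$ of $E_k$ by type, as $D'=\partial+\beta$ with $\beta$ of type $(0,1)$.
Scaling the Higgs field by $z$ with $|z|=1$ changes $D'$ into $\partial+z^{-1}\beta$:
in (S2), scale the Higgs field of $H$ and the $(1,0)$-part of $\eta$.
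The grading gives an isomorphism between $E_k$ and the scaled object.
Since $D'$ is intrinsic, it follows that $\partial$ has degree $0$ and $\beta$ has degree $1$.
So the flag $\bigoplus_{j\ge i}E_k^j$ is holomorphic in the flat bundle, and it is stable under $\nabla_v$ because $E_k$ is killed.

A $\CC[t]$-linear endomorphism of $E_{k,o}$ preserving this flag is given, in a homogeneous basis,
by polynomials whose degrees are at most the length of $F^\bullet E$.
Lemma~\ref{codim} now gives the claim.
Thus $\fg=\lim\fg_k\subset\mathfrak{sl}_n(\CC[[t]])$ has finite-dimensional derived algebra.

Next, $\fg$ acts absolutely irreducibly on $\CC((t))^n$.
Otherwise it would preserve a nonzero proper direct summand of some $\CC[[t^{1/m}]]^n$.
By (S1), the reductions of this summand would give compatible Higgs subbundles of degree zero.
Grothendieck's existence theorem would then give a Higgs subbundle of degree zero in $\cE$ over $\CC[[t^{1/m}]]$.
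Its generic fibre contradicts the stability of $E$.

So the $\CC((t))$-span of $\fg$ is semisimple, and it is also the span of $[\fg,\fg]$.
It follows that $\fg$ acts faithfully on $[\fg,\fg]$ and has no nonzero solvable ideal.
Hence $\fg$ is a finite-dimensional semisimple complex Lie algebra.
The kernel of $\fg\to\fg_1$ is a residually nilpotent ideal, so it is zero.

For $\xi\in T_oW$, contraction of Higgs fields with $\xi$ is a tensor derivation of the fibre functor.
Therefore $t\theta(\xi)\in\fg$.
This element is nilpotent in the faithful representation $E_{1,o}$, and so in every representation of $\fg$.
Thus $\theta$ is nilpotent at $o$.
The same holds at every point of the dense integral curve, and hence everywhere.
\end{proof}

\begin{proposition}\label{constant}
Let $N$ be an irreducible component of the stable locus in $M_{\mathrm{Dol}}(X,n)$, all of whose points are killed.
Then $f^*$ is constant on $N$.
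\end{proposition}

\begin{proof}
Let $N_{\mathrm B}$ be the corresponding Betti component.
Choose a finite \'etale cover $W'\to W$ on which its geometric generic representation has connected monodromy.
Over a smooth connected variety $Y$ dominating $N_{\mathrm B}$, the family restricted to $W'$ splits as $\bigoplus_j\sigma_{j,s}$.
We can arrange that $\sigma_{j,s}$ is irreducible with connected monodromy for very general $s\in Y$.

For such $s$, Lemma~\ref{nilpotent} shows that the Higgs field of $\sigma_{j,s}$ has a single eigenform $\omega_j(s)\in H^0(W',\Omega^1)$.
By the rank one correspondence, $\re\omega_j(s)\in H^1(W',\RR)$ is a fixed nonzero multiple of $\log|\det\sigma_{j,s}|$.
Let $Q\subset H^1(W',\RR)$ be spanned by the differences $\re\omega_j(s)-\re\omega_j(s')$.
This subspace is rational.
Indeed, for units $u_i$ on $Y$ and real numbers $a_i$, the function $\sum a_i\log|u_i|$ is constant
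exactly when $\sum a_i\operatorname{div}(u_i)=0$ on a smooth compactification, and this is a rational condition on the $a_i$.

By density and continuity of the Hitchin map, every point of $N$ has single-valued eigenforms on $W'$,
with real parts in a fixed finite union of translates of $Q$.
Since $N$ is stable under scaling, this union contains $\re(\CC\omega)$ for each eigenform $\omega$.
Hence $\re(\CC\omega)\subset Q$.
So $Q$ is the real part of the complex span of all eigenforms, and it is a rational Hodge substructure.

It follows that $Q$ is the pullback of $H^1$ along a map from $W'$ to an abelian variety.
All the eigenforms vanish on $v$, so this map is constant. Thus $Q=0$, and all Higgs fields in $f^*N$ are nilpotent.
By properness of the Hitchin map, $f^*N$ is relatively compact.
So the morphism from $N_{\mathrm B}$ to the affine variety $M_{\mathrm B}(W,n)$ is bounded, and therefore constant.
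\end{proof}

\subsection{Counting restrictions}
Fix $n$. Let $\Sigma$ be the set of isomorphism classes of the $f^*\rho$,
for $\rho$ an irreducible complex local system of rank $n$ on $X$ with determinant of finite order.
Define $\Sigma_\ell$ in the same way from $\ell$-adic local systems.
An embedding $\overline\QQ_\ell\to\CC$ gives an injection $\Sigma_\ell\to\Sigma$.

\begin{lemma}\label{count}
For every prime $\ell$ we have $\#\Sigma_\ell=\#\Sigma$ in $\mathbb N\cup\{\infty\}$.
\end{lemma}

\begin{proof}
We use the following result of de Jong--Esnault~\cite[Section 2.2]{dJE}.
Let $M$ be the reduced moduli scheme, over a number ring, of irreducible local systems of rank $n$ with a given torsion determinant.
Let $z$ be a closed point of its smooth locus, of large residue characteristic $\ell_0$.
Then on a general reduction of $X$ to a finite field, $z$ lifts to a geometrically irreducible arithmetic
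$\ell_0$-adic local system with that determinant.

Suppose that $\rho_1,\dots,\rho_m$ give distinct elements of $\Sigma$.
Having pairwise distinct characters on $\pi_1(W)$ is an open condition on the product of their moduli schemes,
and it holds at a point of characteristic zero.
So it holds at a tuple $(z_1,\dots,z_m)$ of points as above, with a common $\ell_0$.
Choose a general reduction of $f$ to a finite field $\mathbb F_q$ with $\ell\nmid q$.
After enlarging $q$ and twisting, we get lisse sheaves $L_i$ on $X_{\mathbb F_q}$ with finite determinant,
which are pairwise geometrically nonisomorphic on $W_{\mathbb F_q}$.
They are pure of weight zero and have $\ell$-adic companions~\cite{Laf02,Dri12}.

On a smooth geometrically connected variety of dimension $d$, pure sheaves $A$ and $B$ of weight zero are geometrically semisimple.
The dimension of their geometric $\Hom$ is the number of poles of $L(A^\vee\otimes B,t)$ of absolute value $q^{-d}$.
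So it is unchanged by passing to companions.
Hence the companions of the $L_i$ are geometrically irreducible on $X$ and pairwise geometrically nonisomorphic on $W$.
Pulling back along specialization gives $m$ elements of $\Sigma_\ell$.
\end{proof}

Call $p$ \emph{good in rank $n$} if the $\overline\ZZ_p$-points are Zariski dense in $\Hom(\Pi,\GL_n)_{\overline\QQ_p}$.
All but finitely many primes are good.
To see this, choose a Galois stable finite set of $\overline\QQ$-points that meets each geometric component.
If they are integral at $p$, then so are small $p$-adic neighbourhoods of them, and these are Zariski dense.

\begin{theorem}\label{kernel}
Suppose that $E(L)$ is killed for every $\ZZ_p$-local system $L$ on $X$.
\begin{enumerate}
\item Every semisimple complex representation of $\Pi$ has finite image on $\pi_1(W)$.
\item If $p$ is good in rank $n$, the same holds for every complex representation of rank $n$.
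\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: $\Sigma_p$ is finite in every rank.}
Let $L$ be an irreducible $p$-adic local system, defined over a finite extension $K$ of $\QQ_p$.
Let $J\subset K[\Pi]$ be its annihilator.
As $\Pi$ is finitely generated, $K[\Pi]/J^k$ is finite-dimensional.
It has a $\Pi$-stable lattice because its composition factors do. So its Higgs bundle is killed.

By (P2), any iterated self-extension of $E(L)$ comes from a $C$-representation annihilated by some $J^k$.
That representation is a quotient of a sum of copies of $(K[\Pi]/J^k)\otimes_KC$, so the extension is killed.
This applies to the universal Higgs bundle over each infinitesimal neighbourhood of $E(L)$ in the framed moduli scheme.
Hence every irreducible component through $E(L)$ is killed.

By Lemma~\ref{stable} and Proposition~\ref{constant}, there are only finitely many possibilities for $f^*E(L)=E(f^*L)$ in each rank.
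By (P2) on $W$, this bundle determines $f^*L$.

\emph{Step 2: all restrictions are killed.}
In rank one, Step 1 says that $H_1(W,\ZZ)\to H_1(X,\ZZ)$ has finite image.
So any irreducible representation of $\Pi$ acquires finite determinant after a twist by a character that is trivial on $W$.
Thus $\Sigma$ contains the restrictions of all irreducible representations of rank $n$.
By (S1) it is in bijection with the set $\Sigma_{\mathrm{Dol}}$ of restrictions of stable objects of rank $n$ in $\cH(X)$.
By Step 1 and Lemma~\ref{count}, the injection
\[
\Sigma_p\longrightarrow\Sigma_{\mathrm{Dol}},\qquad f^*L\longmapsto f^*E(L),
\]
is a map between finite sets of the same size. So it is onto, and every element of $\Sigma_{\mathrm{Dol}}$ is killed.

\emph{Step 3: proof of (1).}
Let $\sigma$ be the direct sum of the elements of $\Sigma$.
Its character is rational, since $\operatorname{Aut}(\CC)$ permutes $\Sigma$.
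It is integral, since $\Sigma_\ell=\Sigma$ for every $\ell$.
The trace form is nondegenerate on the semisimple algebra spanned by the monodromy group $\Lambda$ of $\sigma$.
Hence $\Lambda$ is discrete.

The connected group $\CC^\times$ fixes the finite set $\Sigma_{\mathrm{Dol}}$ pointwise.
So $\sigma$ underlies a polarized complex variation of Hodge structure, with a holomorphic period map $W\to\Lambda\backslash\mathcal D$.
By Step 2 this map is constant along the integral curve of $v$.
Its fibres are algebraic by Chow's theorem, so it is constant.
Thus $\Lambda$ fixes a point of the period domain $\mathcal D$. Being discrete and relatively compact, it is finite.

\emph{Step 4: proof of (2).}
The sets $\Sigma$ are finite in ranks up to $n$.
So there is one finite \'etale cover $W'\to W$ on which all representations $\rho$ of $\Pi$ of rank $n$ are unipotent.
They factor through a fixed finite-dimensional quotient of the unipotent completion of $\pi_1(W')$, and they depend algebraically on $\rho$.
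Let $\mathcal U$ be the quotient of that group by their common kernel.

The subspace $Q=\Hom(\mathcal U,\mathbb G_a)\subset H^1(W',\CC)$ is rational.
It equals $\operatorname{Ext}^1(1,1)$ in the Tannakian category generated by the restricted representations.
By (S1) this category is stable under scaling Higgs fields.
So $Q$ is a Hodge substructure, and $Q=a^*H^1(A,\CC)$ for a map $a\colon W'\to A$ to an abelian variety.

As $p$ is good, finitely many $p$-adic local systems on $X$ already give a faithful representation of $\mathcal U_C$.
So the $p$-adic Higgs bundle of every representation of $\mathcal U_C$ is killed.
By (P2) on $A$, each $\omega\in H^0(A,\Omega^1)$ occurs as the Higgs field of an extension of the trivial representation by itself.
Its pullback is a representation of $\mathcal U_C$, so $a^*\omega$ vanishes on $v$.
Hence $a$ is constant, $Q=0$, and $\mathcal U$ is trivial.
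\end{proof}

\subsection{Perfectoid covers}
We now combine the two halves. Theorem~\ref{intro large} is the case $S=X$ of the next statement.
Proper algebraic spaces have rigid analytifications by~\cite{CT09}.

\begin{theorem}\label{main}
Let $X\to S$ be a surjection onto a proper algebraic space that induces an isomorphism on fundamental groups.
Let $\rho\colon\Pi\to\GL_n(\CC)$ have infinite image on $\pi_1(W)$ whenever $W$ is smooth, connected and projective
and $W\to X\to S$ is nonconstant.
Suppose that $\rho$ is semisimple, or that $p$ is good in rank $n$.

Then there is a $\ZZ_p$-local system $L$ on $S$ such that $U_L$ is affinoid perfectoid for every affinoid open $U\subset S$.
In particular $\wt S$ is perfectoid.
\end{theorem}

\begin{proof}
Let $Y\subset S$ be closed and irreducible.
Choose a smooth projective $Y'\to X$ that is generically finite onto $Y$.
For each $L$, let $K_L$ be the kernel of the Higgs field of $E(L)|_{Y'}$ on the generic tangent space of $Y'$.
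Since $K_{L\oplus L'}=K_L\cap K_{L'}$, some $K_L$ is contained in all the others.

Suppose that it contains a vector field $v\ne0$.
Take the germ of integral curve of $v$ through a general point, and let $W$ resolve its Zariski closure.
Then $W\to S$ is nonconstant, and $v$ induces a rational vector field on $W$ with a dense integral curve.
This vector field kills every $E(L)$, so Theorem~\ref{kernel} contradicts the hypothesis on $\rho$.

Hence $K_L=0$. By (P1), $L$ is immersive on a dense Zariski open of $Y'$, and so on one of $Y$.
By noetherian induction and direct sums, a single $L$ is immersive on all the strata of a finite stratification of $S$.
Now Theorem~\ref{criterion} applies.
Finally, $\wt S$ is a limit of spaces finite \'etale over $S_L$, so it is perfectoid by almost purity.
\end{proof}

\begin{corollary}\label{convex}
Theorem~\ref{intro convex} holds.
\end{corollary}

\begin{proof}
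By Selberg's lemma we may pass to a finite cover and assume that $\Pi$ is torsion-free.
By~\cite{EKPR12}, the universal cover of $X(\CC)$ has a proper map with connected fibres onto a normal Stein space.
The group $\Pi$ acts on that space properly discontinuously, and hence freely.
The quotient $S$ is a normal Moishezon space, so it is a proper algebraic space.

The map $X\to S$ has connected fibres and induces an isomorphism on fundamental groups.
It contracts every $W\to X$ with finite image in $\Pi$.
So Theorem~\ref{main} applies, and $\wt X=X\times_S\wt S\to\wt S$ is the map required in (1).

If the universal cover is Stein, then $S=X$ and $\wt X$ is perfectoid.
If it is not, then a fibre of $X\to S$ contains a curve, so some nonconstant map from a rigid disc to $X$ lifts to $\wt X$.
But a perfectoid $C$-algebra is topologically generated by elements having all $p$-power roots, and on a disc such functions are constant.
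So $\wt X$ is not perfectoid.
\end{proof}

\end{document}
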